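# Scalar wigs capture the bound field of a Schwarzschild black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every massive scalar field of finite proper energy on a Schwarzschild black hole is the sum of a convergent series of quasi-resonant modes (scalar wigs), a wave with frequencies above the mass gap, and a remainder that decays faster than any power of time. This holds in the energy norm, for all values of the two masses, with no symmetry or compact support assumed. The energy of the series is comparable to the sum of the energies of its terms, uniformly in time and angular momentum. For light fields the modes become orthogonal, and the series reproduces the bound part of the solution with an error that is small at all times.

---

*I- Introduction.* A Schwarzschild black hole (BH) has no static scalar hair [1], yet a massive scalar field (SF) can stay close to it for a very long time. Barranco *et al.* [2] related these "wigs" to the quasi-resonant modes, whose lifetimes for $M\mu\ll1$ go back to Detweiler [3]. They also gave numerical evidence that broad classes of data settle into combinations of such modes. They later computed the amplitudes as residues of the Green's function, for compactly supported data with fixed angular momentum, and tested the superposition numerically [4] (see [5] for related formalisms).

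The rigorous expansions and decay estimates known to us are local in frequency or in space. Pachón [6] constructed each mode, with its width, as $M\mu\to0$. For localized data, the field in a bounded region decays as $t^{-5/6}$ in each harmonic [7], and at least as fast as $t^{-5/6+1/23}$ after summing the harmonics [8]. Sums of quasi-bound residues enter similar estimates for the Proca field [9], and the general resonance expansions for trapping systems use spatial cutoffs [10]. Far from the BH, quasimodes rule out a uniform polynomial rate even for data with polynomial falloff [8].

Here we prove the expansion suggested in [2] globally in the exterior, for arbitrary masses, and for all overtones and harmonics at once. Its remainder decays at a uniform rate, although the solution has no such rate.

*II- Three parts of the field.* We use units with $G=c=\hbar=2M=1$, so that $\mu$ stands for $2M\mu$. Write $\Phi=\sum_{\ell m}u(t,x)Y_{\ell m}/r$, with $x=r-1+\ln(r-1)$. The Klein-Gordon equation becomes
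$$u_{tt}-u_{xx}+Vu=0,\qquad V=\Big(1-\frac1r\Big)\Big(\frac{\ell(\ell+1)}{r^2}+\frac1{r^3}+\mu^2\Big). \tag{1}$$
With $\varrho=\frac12(|u_t|^2+|u_x|^2+V|u|^2)$, the conserved energy is $E=\sum_{\ell m}\int\varrho\,dx$. Our only hypothesis is
$$\mathcal E:=\sum_{\ell m}\int_{t=0}(1-1/r)^{-1/2}\varrho\,dx<\infty .$$
It holds whenever static observers assign a finite proper energy to the data.

Let $\Sigma_\tau$ be the surface given by $t=\tau$ for $x\ge0$ and by $t+x=\tau$ for $x\le0$. It extends from the future horizon to spatial infinity. We denote the energy through it by $\|\Phi\|_\tau^2$.

For $u=e^{-i\omega t}rR(r)$ and $\Delta=r(r-1)$, Eq. (1) reads
$$(\Delta R')'+\Big[\frac{\omega^2r^3}{r-1}-\mu^2r^2-\ell(\ell+1)\Big]R=0. \tag{2}$$
Define $k=\sqrt{\mu^2-\omega^2}$ with $\mathrm{Re}\,k>0$, and $\nu=\mu^2/(2k)-k$. The ingoing solution $R_\omega$ is $(r-1)^{-i\omega}$ times a function that is analytic and equal to one at $r=1$. The decaying solution is $R_\infty\sim e^{-kr}r^{\nu-1}$.

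A *quasi-resonance* is a frequency $\omega_j$, with $\gamma_j:=-\mathrm{Im}\,\omega_j>0$, at which these two solutions are proportional. The label $j$ includes $\ell$ and $m$. The mode $\Phi_j$ has infinite energy at $t=0$, as stressed in [2]. It is regular on the future horizon, however, so we can normalize it by $\|\Phi_j\|_0=1$.

We shall prove that for every $\mu>0$ there are positive constants $\varepsilon,K,C,C_N$ with the following properties. The sums run over all quasi-resonances with $|\mathrm{Re}\,\omega_j|<\mu+\varepsilon$ and $\gamma_j<\varepsilon$, and $\tau\geq0$ is arbitrary.

**(A)** *The modes form a Riesz basis of their closed span. For all square-summable $a_j$,*
$$K^{-1}\sum_j|a_j|^2e^{-2\gamma_j\tau}\le\Big\|\sum_ja_j\Phi_j\Big\|_\tau^2\le K\sum_j|a_j|^2e^{-2\gamma_j\tau}.$$

**(B)** *In the future of $\Sigma_0$, every solution with $\mathcal E<\infty$ splits linearly as*
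$$\Phi=\sum_jc_j\Phi_j+\Phi_{\rm free}+\Phi_{\rm rem}.$$
*Here $\Phi_{\rm free}$ is a global solution containing only frequencies $|\omega|\ge\mu$, and for every $N$*
$$\sum_j|c_j|^2+E(\Phi_{\rm free})\le C\mathcal E,\qquad\|\Phi_{\rm rem}\|_\tau\le C_N(1+\varepsilon\tau)^{-N}\mathcal E^{1/2}.$$
*The series converges unconditionally. For generic data it decays more slowly than any prescribed rate.*

**(C)** *For small $\mu$ one can take $\varepsilon=\mu$, with $C$ and $C_N$ independent of $\mu$, and $K\to1$ as $\mu\to0$. If $\Pi$ is the spectral projection onto the bound frequencies $|\omega|<\mu$, then*
$$\sup_{\tau\ge0}\Big\|\Pi\Phi-\sum_jc_j\Phi_j\Big\|_\tau\le o(1)\,\mathcal E^{1/2},$$
*where $o(1)$ depends only on $\mu$ and vanishes as $\mu\to0$.*

*III- Horizon signals.* We first reduce these statements to questions about functions of one variable. Different harmonics are orthogonal, so we fix $(\ell,m)$ and keep track of the uniformity of the constants.

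With the Wronskian $[f,g]=\Delta(fg'-f'g)$, define
$$S(\omega)=-\frac{[R_{-\omega},R_\infty]}{[R_\omega,R_\infty]},\qquad p_\omega=r(R_{-\omega}+SR_\omega).$$
Then $p_\omega\propto rR_\infty$, and $p_\omega\sim e^{i\omega x}+Se^{-i\omega x}$ at the horizon. On the cuts $|\omega|>\mu$ we take the limit from above.

The denominator has no zeros for $\mathrm{Im}\,\omega>0$, since $-\partial_x^2+V$ is self-adjoint and nonnegative. It has none in the band $-\mu<\omega<\mu$ either: there $R_\infty$ is real while $R_\omega$ carries flux, and $\omega=0$ is excluded by $V>0$. Thus $|S|=1$ in the band, and the poles of $S$ below it are the quasi-resonances.

We use the following standard facts of scattering theory [11], which express the eigenfunction expansion of $-\partial_x^2+V$. A finite-energy solution leaves square-integrable signals on the future and past horizons,
$$F(v)=\lim_{t\to+\infty}u_t(t,v-t),\qquad G(v)=\lim_{t\to-\infty}u_t(t,t-v).$$
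Put $\hat F(\omega)=\int Fe^{i\omega v}dv$. The maps $u\mapsto F$ and $u\mapsto G$ are the adjoints of the isometries
$$U_+[F]=\int\frac{\hat F\,p_{-\omega}}{-i\omega}e^{-i\omega t}\frac{d\omega}{2\pi},\qquad U_-[G]=\int\frac{\hat G\,p_{\omega}}{-i\omega}e^{-i\omega t}\frac{d\omega}{2\pi}$$
from $L^2$ into the energy space. Both $U_+[F]$ and $U_-[G]$ agree with $u$ at all frequencies in the band. Since $p_\omega=Sp_{-\omega}$ there,
$$\hat F=S\hat G\qquad\text{for }|\omega|<\mu. \tag{3}$$
Energy conservation gives $\|u\|_\tau^2=E-\int_{-\infty}^\tau|F|^2dv$, and hence
$$\|U_+[F]\|_\tau^2=\int_\tau^\infty|F|^2dv. \tag{4}$$

Now take a quasi-resonant mode, and multiply its data at $t=0$ by a cutoff that equals one for $x>-1$ and zero for $x<-2$. The resulting solution $\tilde u_j$ has finite energy and coincides with the mode in the future of $\Sigma_0$. Because $\|\tilde u_j\|_\tau\to0$, all its energy crosses the horizon, so it lies in the range of $U_+$. By Eq. (4), and after a choice of phase, the mode therefore equals $U_+[F_j]$ in the future of $\Sigma_0$, where
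$$F_j(v)=\sqrt{2\gamma_j}\,e^{-i\omega_jv}\,\Theta(v). \tag{5}$$

Statements (A) and (B) thus concern expansions in exponentials on a half-line. The idea of treating resonant states in this way, through Carleson's interpolation condition, is due to Pavlov (see [12]). To use it we must control $S$ near the thresholds $\pm\mu$, where the poles accumulate, uniformly in $\ell$.

*IV- Frequencies and characteristic times.* Since $S(-\bar\omega)=\overline{S(\omega)}$, it suffices to study the threshold $+\mu$. We continue Eq. (2) around $r=0$, as in the monodromy method [13], and express the result through a quantum defect [14]. Real-frequency formulas of similar shape appear in [7, 8].

Let $D\sim e^{kr}(-r)^{-\nu-1}$ be the solution that decays as $r\to-\infty$. Let $D^+$ and $D^-$ be its continuations to $r>1$ through the upper and lower half-planes. The asymptotic form holds for $|\arg(-kr)|<3\pi/2$ [15, Ch. 7], so $D^\pm\sim-e^{\pm i\pi\nu}e^{kr}r^{-\nu-1}$. Consequently $e^{-i\pi\nu}D^+-e^{i\pi\nu}D^-$ is a multiple of $R_\infty$.

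Define $W^\pm=[R_\omega,D^\pm]$, $\tilde W^\pm=[R_{-\omega},D^\pm]$ and $e^{2\pi i\delta}=W^+/W^-$. Complex conjugation gives $\tilde W^+/\tilde W^-=e^{2\pi i\delta^*}$, with $\delta^*(\omega)=\overline{\delta(\bar\omega)}$. We obtain the identity of meromorphic functions
$$S=-\frac{\tilde W^-}{W^-}\;\frac{e^{2\pi i\delta^*}-e^{2\pi i\nu}}{e^{2\pi i\delta}-e^{2\pi i\nu}}. \tag{6}$$

As we now show, the ingredients of Eq. (6) are under control in two limits. Put $\lambda=\ell+\frac12$ and $g(\omega)=\lambda^{2i\omega}\Gamma(1-2i\omega)$.

(i) Let $\mu$ stay bounded, with $|\omega|\le3\mu$ and $|\mathrm{Im}\,\omega|\le1/8$. As $\mu/\lambda\to0$ we have, uniformly in $\omega$ and after normalizing $D$,
$$W^\pm=\tfrac12(-1)^\ell g(\omega)[1+o(1)],\qquad\tilde W^\pm=\tfrac12(-1)^\ell g(-\omega)[1+o(1)], \tag{7}$$
$$S=-\frac{g(-\omega)}{g(\omega)}[1+o(1)]\qquad\text{if }\lambda|k|\ge40\mu^2. \tag{8}$$

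(ii) Let $\ell$ and $\mu$ be fixed, and let $\omega\to\mu$ with $\mathrm{Re}\,k>0$. Then $\tilde W^-/W^-$ has a finite nonzero limit, and $\delta\to\delta_0$ with $\mathrm{Im}\,\delta_0<0$.

Both rest on a convexity argument. Set $z=r-1$ for $R_\infty$ and $z=-r$ for $D$. With $s=\ln z$, $\sigma=z/(1+z)$ and $w=(1+z)^{1/2}R$, Eq. (2) becomes
$$w_{ss}=\big[\lambda^2\sigma+\tfrac14\sigma(1-\sigma)+q\big]w,\qquad q=\begin{cases}k^2z^2+(k^2-\omega^2)z-\omega^2&\text{for }R_\infty,\\ \sigma^2(\mu^2z+k^2z^2)&\text{for }D.\end{cases} \tag{9}$$
Both solutions decay along the ray $\arg z=-\frac23\arg k$. On this ray the arguments of $z$, $k^2z^2$, $\sigma$ and $\sigma(1-\sigma)$ lie in $[-\pi/3,\pi/3]$. The first two terms in the bracket therefore have real part at least $\lambda^2|\sigma|/2\ge\lambda^2\min(|z|,1)/4$.

For $R_\infty$ we have $\mathrm{Re}\,q\ge|kz|^2/2-19\mu^2|z|-9\mu^2$. Using $\lambda^2/4+|kz|^2/2\ge\lambda|kz|/\sqrt2$ and the condition in Eq. (8), the bracket has nonnegative real part for $\lambda^2|z|\ge112\mu^2$.

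For $D$ the real part is nonnegative whenever $|z|\ge4$, because then $|\arg\sigma^2|<\pi/6$. In case (i) it is also nonnegative for $|z|\le4$, where $|q|\le164\mu^2|\sigma|$.

In these ranges $|w|^2$ is convex in $\mathrm{Re}\,s$ and tends to zero, so it is nonincreasing. Consider any sequence of parameters along which the equation and the ray converge, and normalize the Cauchy data of $w$ at one point. Every subsequential limit is a nonzero solution of the limiting equation that is bounded along the ray. In each case below that solution is unique up to a factor, and so $w$ converges to it.

To prove (i), it is enough to consider two kinds of sequences: those with $\ell$ fixed and $\mu\to0$, and those with $\lambda\to\infty$ and $\mu,\omega$ convergent. For the first kind the limit is Legendre's equation, and
$$R_{\pm\omega}\to P_\ell(2r-1),\qquad R_\infty\to Q_\ell(2r-1),\qquad D\to Q_\ell(1-2r).$$
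Since $g\to1$, the Legendre Wronskian gives Eqs. (7) and (8).

For the second kind put $\zeta=\lambda^2z$. The bracket in Eq. (9) tends to $\zeta-\omega^2$ or to $\zeta$, locally uniformly in the $\zeta$-plane. Thus
$$R_\infty\to K_{2i\omega}(2\sqrt\zeta),\qquad R_{\pm\omega}/g(\pm\omega)\to I_{\mp2i\omega}(2\sqrt\zeta),\qquad D\to K_0(2\sqrt\zeta).$$
The first two limits prove Eq. (8).

For Eq. (7) we must carry $D$ across $0<r<1$. With $r=\sin^2(\theta/2)$, the function $f=(\sin\theta)^{1/2}R$ satisfies
$$f_{\theta\theta}+\Big[\lambda^2+\frac1{4\sin^2\theta}+\mu^2r^2+\frac{\omega^2r^3}{1-r}\Big]f=0 .$$
Up to a bounded term, the bracket is $\lambda^2+1/(4\theta^2)$ for $\theta\le\pi/2$, and $\lambda^2+(\frac14+4\omega^2)/(\pi-\theta)^2$ for $\theta\ge\pi/2$. These give Bessel equations of orders $0$ and $-2i\omega$.

The functions $\sqrt yJ_a(y)$ and $\sqrt yY_a(y)$ are bounded for $y>0$, locally uniformly in $|\mathrm{Re}\,a|<1/2$. Hence the Volterra equations starting at $\theta=0$ and $\theta=\pi$ have kernels of size $O(1/\lambda)$. The corrections they produce vanish faster at the endpoints than the Frobenius solutions do.

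Near $\theta=0$, the continuation of $K_0(2\sqrt\zeta)$ is $\pm\frac{i\pi}2H_0^{(1,2)}(\lambda\theta)$. Near $\theta=\pi$, the continuation of $R_\omega$ through the same half-plane starts as $e^{\pm\pi\omega}g(\omega)J_{-2i\omega}(\lambda(\pi-\theta))$. At $\theta=\pi/2$ we therefore find, for $D^\pm$ and $R_\omega$ respectively,
$$f=\sqrt{\frac{\pi}{2\lambda}}\,\big[e^{\pm i(\lambda\theta+\pi/4)}+o(1)\big],$$
$$f=\sqrt{\frac{2}{\pi\lambda}}\,(-1)^\ell e^{\pm\pi\omega}g(\omega)\big[\cos(\lambda\theta-\tfrac\pi4-i\pi\omega)+o(1)\big].$$
These formulas can be differentiated, with errors $o(\lambda)$ inside the brackets. Since $[\cdot,\cdot]$ is $-1/2$ times the $\theta$-Wronskian of the functions $f$, Eq. (7) follows.

In case (ii), the normalized $D$ converges to the real solution $D_0\sim(-r)^{-3/4}e^{-2\mu\sqrt{-r}}$ at $\omega=\mu$. This asymptotic form remains valid for $|\arg(-r)|\le\pi$. We compare the conserved fluxes $\mathrm{Im}(\bar R\Delta R')$.

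On $r>1$, the solution $D_0^+$ has flux $\mu$, its conjugate $D_0^-$ has flux $-\mu$, and $R_\mu$ has flux $-\mu$. Expanding $R_\mu$ in $D_0^\pm$ gives $|W^+|>|W^-|$.

Near $r=0$ write $D_0=\alpha+\beta\ln(-r)+o(1)$, with $\alpha,\beta$ real. On $0<r<1$ the continuation $D_0^-$ then has flux $\pi\beta^2\ge0$. The continuation of $R_\mu$, which behaves as a multiple of $(1-r)^{-i\mu}$, has negative flux. They cannot be proportional, so $W^-\ne0$. Since $\tilde W^-=\overline{W^+}$ at threshold, (ii) is proved.

We can now locate the poles. Use $\nu$ as a coordinate near threshold, on the region $Z=\{\mathrm{Re}\,\nu>0,\ |\nu|>\nu_0\}$, where
$$\frac{d\omega}{d\nu}=\frac{\mu^3}{4\nu^3}\big[1+O(\mu^2/|\nu|^2)\big]. \tag{10}$$
Call $\ell$ *weakly coupled* if $\mu/\lambda$ is below a sufficiently small constant. For given $\mu$ this excludes finitely many $\ell$, and for small $\mu$ it excludes none.

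For weakly coupled $\ell$ we use (i), with $\nu_0=\lambda/400$ and with $\delta_0$ replaced by $0$. Every point near $\mu$ not covered by Eq. (8) then has $|\nu|>4\nu_0$. For the other $\ell$ we use (ii), with $\nu_0$ large. In both cases $|\delta-\delta_0|\le b/4$ on $Z$, where $b=\frac12\min(\nu_0,\frac14)$. The constants implied below by $\lesssim$ and $\asymp$ are uniform over all weakly coupled $\ell$ and bounded $\mu$.

Let $n$ be a positive integer with $|n+\delta_0|>2\nu_0$. Cauchy's estimate gives $|d\delta/d\nu|\le1/4$ on the disc $|\nu-n-\delta_0|\le b$. Hence this disc contains exactly one solution of
$$\nu_n=n+\delta(\nu_n),$$
and $|\nu-\delta(\nu)-n|\asymp|\nu-\nu_n|$ on it. Outside these discs, and for $|\nu|\ge4\nu_0$, the quantity $\nu-\delta$ stays at distance at least $3b/4$ from the integers.

Put $d(\nu)=\min(1,\inf_n|\nu-\nu_n|)$. Then $|\sin\pi(\nu-\delta)|\asymp d(\nu)e^{\pi|\mathrm{Im}\,\nu|}$, and Eq. (6) gives
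$$|S|\asymp\Big|\frac{\tilde W^-}{W^-}\Big|\,\frac{d(\bar\nu)}{d(\nu)}\qquad(|\nu|\ge4\nu_0). \tag{11}$$
The prefactor is bounded for $\mathrm{Im}\,\omega\le0$, because $|g(-\omega)/g(\omega)|\asymp\lambda^{4\,\mathrm{Im}\,\omega}$.

Real roots $\nu_n$ cancel in Eq. (11). The nonreal ones are simple poles, necessarily with $\mathrm{Im}\,\nu_n<0$. Integrating Eq. (10) along segments, we find
$$\gamma_n\asymp\frac{\mu^3|\mathrm{Im}\,\nu_n|}{n^3},\qquad|\omega_n-\omega_{n'}|\gtrsim\mu^3\Big|\frac1{n^2}-\frac1{n'^2}\Big|,\qquad|\mathrm{Res}_{\omega_n}S|\lesssim\gamma_n. \tag{12}$$
Statement (ii) holds for every $\ell$. It shows that each harmonic has infinitely many modes, with lifetimes growing as $n^3$, whatever the value of $\mu$.

Statement (A) now follows. Let $h=\sup_n|\mathrm{Im}\,\nu_n|$. By Eq. (12),
$$\frac{\gamma_n\gamma_{n'}}{|\omega_n-\omega_{n'}|^2}\lesssim\frac{h^2}{(n-n')^2}.$$
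Pairs involving a mirror pole $-\bar\omega_{n'}$ contribute at most a multiple of $h^2(nn')^{-3}$. The Carleson constant $\kappa$ of the poles thus obeys
$$\kappa^2:=\inf_j\prod_{j'\ne j}\Big|\frac{\omega_j-\omega_{j'}}{\omega_j-\bar\omega_{j'}}\Big|^2=\inf_j\prod_{j'\ne j}\Big(1+\frac{4\gamma_j\gamma_{j'}}{|\omega_j-\omega_{j'}|^2}\Big)^{-1}\ge e^{-O(h^2)}.$$

By Earl's theorem [16], any unimodular values on such a sequence are interpolated by an analytic function on the half-plane with supremum arbitrarily close to, or below, $\Lambda=(1+\sqrt{1-\kappa^2})^2/\kappa^2$. The $\hat F_j$ are normalized reproducing kernels of the Hardy space, so they are eigenvectors of the adjoints of multiplication operators. Changing the signs of the $a_j$ therefore changes $\|\sum a_jF_j\|$ by a factor of at most $\Lambda$.

Averaging over all signs, a classical argument [12], gives (A) at $\tau=0$ with $K=\Lambda^2$. Time translation gives it for all $\tau$. Moreover $h\to0$ as $\mu/\lambda\to0$, by Eq. (7). Hence $K$ is uniform in $\ell$, and tends to one as $\mu\to0$.

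*V- Expansion of arbitrary configurations.* We turn to (B), writing $\omega=\xi-i\gamma$. The part $v>v_0$ of the past horizon depends only on the data in $x<-v_0$, so
$$\int_{v_0}^\infty|G|^2dv\le\int_{-\infty}^{-v_0}\varrho\,dx .$$
Since $(1-1/r)^{-1/2}\ge e^{-x/2}$, it follows that $\int(1+e^{v/2})|G|^2dv\le2\mathcal E$. Thus $\hat G$ is analytic for $0<\gamma<1/4$, with $L^2$ norm $O(\mathcal E^{1/2})$ on horizontal lines. For $\gamma\le1/8$ it also satisfies $|\hat G|\lesssim(\mathcal E/\gamma)^{1/2}$. Furthermore,
$$\sum_j\gamma_j|\hat G(\omega_j)|^2\lesssim\mathcal E. \tag{13}$$
For the part of $G$ with $v<0$, this is the Bessel inequality implied by (A). The part with $v>0$ has a bounded transform for $\gamma\le1/8$, and $\sum_j\gamma_j\lesssim1$ by Eq. (12).

Consider the rectangle $|\xi|<\mu+\varepsilon$, $0<\gamma<\varepsilon$. For weakly coupled $\ell$ take $\varepsilon=\min(\mu,1/8)$. In a layer of width $\varepsilon/2$ along its three nonreal sides, $|k|^2\ge\mu\varepsilon/2$. There Eq. (8) shows that $S$ is analytic and bounded.

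For the finitely many other $\ell$ take a common smaller $\varepsilon$. We choose it so that the closed rectangle contains only the poles found above, and none on its boundary. This is possible because $S$ is analytic along the band. Again $S$ is bounded in some boundary layer.

In all cases Eqs. (8) and (11) show that the boundary values $S_-(\xi)=S(\xi-i0)$ are bounded for $|\xi|<\mu+\varepsilon$. In the band they equal $S$.

Choose smooth cutoffs $\chi_0(\xi)$ and $\chi_1(\gamma)$ that pass from one to zero inside the layer, and set
$$\chi(\omega)=\chi_1(\gamma)\sum_{l=0}^N\chi_0^{(l)}(\xi)\frac{(-i\gamma)^l}{l!}.$$
Then $\bar\partial\chi$ is supported in the layer, and $|\bar\partial\chi|\le C_N\gamma^N\varepsilon^{-N-1}$.

Apply Stokes' theorem to $\chi S\hat Ge^{-i\omega v}$ in the rectangle. We excise the thresholds along the arcs $|\nu|=n+\frac12+\mathrm{Re}\,\delta_0$ and their mirror images. On these arcs $S$ is bounded, by Eq. (11). They shrink to $\pm\mu$ with radius $O(n^{-2})$, so the bound $|\hat G|\lesssim(\mathcal E/\gamma)^{1/2}$ makes their contribution $O(1/n)$. Letting $n\to\infty$, we obtain for $v>0$
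$$\int\chi_0S_-\hat Ge^{-i\xi v}\frac{d\xi}{2\pi}=\sum_jc_jF_j(v)+F_{\rm rem}(v), \tag{14}$$
where
$$c_j=-\frac{i\,\hat G(\omega_j)}{\sqrt{2\gamma_j}}\,\mathrm{Res}_{\omega_j}S,\qquad F_{\rm rem}=-\frac i\pi\iint\bar\partial\chi\,S\hat G\,e^{-i\omega v}\,d\xi\,d\gamma .$$

Equations (12) and (13) give $\sum|c_j|^2\lesssim\mathcal E$, so the series converges unconditionally by (A). Equation (14) shows that $F_{\rm rem}$ does not depend on $N$. By Plancherel's theorem,
$$\|F_{\rm rem}\|_{L^2(\tau,\infty)}\le C_N\int_0^\varepsilon\frac{\gamma^Ne^{-\gamma\tau}}{\varepsilon^{N+1}}\,\|\hat G(\cdot-i\gamma)\|_{L^2(|\xi|<\mu+\varepsilon)}\,d\gamma\le\frac{C_N'\,\mathcal E^{1/2}}{(1+\varepsilon\tau)^{N}}. \tag{15}$$

Define $\hat F_{\rm free}=\hat F-\chi_0S_-\hat G$, which vanishes in the band by Eq. (3). Put
$$u_{\rm free}=u-U_+[F]+U_+[F_{\rm free}],\qquad u_{\rm rem}=U_+[\Theta F_{\rm rem}].$$
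Then $u_{\rm free}$ has energy $O(\mathcal E)$ and contains only frequencies $|\omega|\ge\mu$. Equations (4), (5), (14) and (15) give the decomposition (B) for one harmonic, and we sum over $(\ell,m)$.

If the smaller $\varepsilon$ was needed, some modes with weakly coupled $\ell$ may lie outside the smaller rectangle. They are finite in number, because all such poles satisfy $|k|<40\mu^2/\lambda$ and accumulate only at $\pm\mu$. They decay exponentially, and we include them in $\Phi_{\rm rem}$.

For compactly supported data, the eigenfunction expansion gives $\hat G(\omega)=\frac12\int_{t=0}(u_t-i\omega u)\,p_{-\omega}\,dx$. Since $p_{-\omega_j}=rR_{\omega_j}$, our coefficients reduce to the overlap integrals of [4].

It remains to show that the series cannot be absorbed into the other two terms. Fix $\ell$ and $\tau$, and take as data the cut-off modes $\tilde u_n$ of Sec. III, with $n\to\infty$. Their $\mathcal E$ stays bounded, and $F=F_n$ for $v>0$.

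The function $F_n\Theta(v-\tau)$ has norm tending to one. It is asymptotically orthogonal to $F_{\rm rem}$, because it tends uniformly to zero while Eq. (15) bounds $F_{\rm rem}$ in $L^1$. It is also asymptotically orthogonal to $F_{\rm free}$, because only a fraction $O(\gamma_n/(\mu-\mathrm{Re}\,\omega_n))=O(1/n)$ of its spectrum lies outside the band.

The series therefore retains norm at least $1-o(1)$ on $\Sigma_\tau$. The uniform boundedness principle now applies. Given any positive function $\varphi(\tau)\to0$, there is a dense $G_\delta$ set of data for which $\|\sum c_j\Phi_j\|_\tau/\varphi(\tau)$ is unbounded. This completes the proof of (B).

*VI- Light fields.* For small $\mu$ every $\ell$ is weakly coupled. Hence $\varepsilon=\mu$, the constants are uniform, and $K\to1$. Only the comparison with $\Pi\Phi$ remains to be proved.

Let $B=\{\mu<|\xi|<2\mu\}$, and let $G_B$ be the part of $G$ with frequencies in $B$. By Eqs. (3), (4) and (14),
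$$\Big\|\Pi u-\sum_jc_jU_+[F_j]\Big\|_\tau\lesssim\|G_B\|+\|F_{\rm rem}\|_{L^2(0,\infty)}.$$
We show that both terms are $o(1)\mathcal E^{1/2}$, uniformly in $\ell$ and in the data.

On $B$ we have $S=-\lambda^{-4i\omega}[1+o(1)]$. This follows from Eq. (8) where it applies. Elsewhere it follows from Eqs. (6) and (7), since $\nu$ is then imaginary with $|\nu|\ge1/200$.

Put $x_1=\ln(\mu/\lambda^2)$. Because $V\lesssim\lambda^2e^x$, Volterra iteration from the horizon shows that $rR_{\pm\omega}$ and its $x$-derivative agree at $x_1$ with those of $e^{\mp i\omega x}$, up to $O(\mu)$. Therefore
$$p_\omega(x_1)=\lambda^{-2i\omega}(\mu^{i\omega}-\mu^{-i\omega})+o(1)=o(1),\qquad\partial_xp_\omega(x_1)=O(\mu).$$

The solution $U=U_-[G_B]$ emerges entirely from the past horizon. Its energy in $x>x_1$ at $t=0$ must have crossed $x_1$, so it is at most
$$\int|U_tU_x|(t,x_1)\,dt\le\sup_B|p_\omega(x_1)|\,\sup_B\Big|\frac{\partial_xp_\omega(x_1)}{\omega}\Big|\,\|G_B\|^2=o(1)\|G_B\|^2 .$$
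The energy of $u$ in $x<x_1$ is at most $e^{x_1/2}\mathcal E\le2\sqrt\mu\,\mathcal E$. The energy inner product of $u$ and $U$ equals $\|G_B\|^2$. Applying the Cauchy-Schwarz inequality on each side of $x_1$ gives $\|G_B\|=o(1)\mathcal E^{1/2}$.

For the second term, take any sequence of harmonics and data with $\mu\to0$. The functions $H(\omega')=(\mu/\mathcal E)^{1/2}\hat G(\mu\omega')$ are bounded in the Hardy space of the strip $-2<\mathrm{Im}\,\omega'<0$. Their boundary values tend to zero in $L^2(1,2)$. Every weak limit thus vanishes on a boundary interval, and hence identically. So $H\to0$ locally uniformly, and dominated convergence in Eq. (15) gives $\|F_{\rm rem}\|_{L^2(0,\infty)}=o(1)\mathcal E^{1/2}$. This proves (C).

Combining (A) and (C), the energy of the bound field outside the BH is
$$\|\Pi\Phi\|_\tau^2=\sum_j|c_j|^2e^{-2\gamma_j\tau}+o(1)\,\mathcal E,$$
uniformly for $0\le\tau<\infty$. The remainder in (B) decays on the scale of the Compton time $1/\mu$. This is a few months for a SF mass of $10^{-22}$ eV, whereas the modes themselves can outlive the present age of the Universe [2].

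Our constants come from compactness arguments and are not explicit. The wave $\Phi_{\rm free}$, which includes the branch-cut contribution, need not be small, and we have neglected backreaction. Within the test-field theory, whatever part of the solution is neither unbound nor rapidly decaying is a convergent sum of scalar wigs.
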